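\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewenvironment{proof}{\par\noindent{\bf Proof:} }{\ \rule{4pt}{4pt}\par\medskip}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
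\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Car}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\begin{center}
{\Large\bf Generic vanishing for hyperholomorphic bundles and the sign
of the Milnor genus of a hyperk\"ahler manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
\hspace{0.15\linewidth}
\begin{minipage}[t]{0.75\linewidth}
We prove that $(-1)^n\int_X\ch_{2n}(X)\geq 0$ for every compact
hyperk\"ahler manifold $X$ of complex dimension $2n$. Nothing is assumed
about its deformation type or its second Betti number. The inequality
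comes from a generic vanishing theorem. If $X$ is simple and has maximal
Picard number, then for infinitely many primes $p$ the Frobenius direct
image of the structure sheaf of its reduction modulo $p$ lifts to an
Azumaya algebra on $X$ itself. After twisting by these algebras, the
cohomology of any hyperholomorphic bundle is asymptotically concentrated
in degree $n$.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{An overview}

The basic problem about compact hyperk\"ahler manifolds is to find out
which ones exist. With this problem in mind, Verbitsky \cite{V-Hilb}
showed that a generic deformation of the Hilbert scheme of points on a K3
surface contains no proper subvarieties of positive dimension. On such a
manifold the intermediate Chern classes are Hodge classes, but no
subvarieties represent them. They nevertheless appear to have strong
positivity properties, which would restrict all hyperk\"ahler manifolds,
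known or not.

Let $X$ be a simple (that is, irreducible) hyperk\"ahler manifold of
complex dimension $2n$. It is expected that
\begin{equation}\label{eq:conj}
 (-1)^n\int_X \ch_{2k_1}(X)\cdots\ch_{2k_r}(X)>0
 \qquad\text{whenever } k_1+\dots+k_r=n .
\end{equation}
See Sawon \cite{Sa}, Oberdieck--Song--Voisin \cite{OSV} and, for a version
with Fujiki constants, Beckmann--Song \cite{BS}. For $r=1$ the integral
is, up to the factor $(2n)!$, the {\bf Milnor genus} of $X$. This is the
Chern number which detects indecomposable elements of the rational complex
cobordism ring. Its sign is known for $n\leq 2$, by Guan's bounds on Betti
numbers \cite{Gu}, and for Beauville's two series, by the formulas of
\cite{OSV}. The general positivity theorems of Hitchin--Sawon \cite{HS}
and Jiang \cite{Ji} concern other classes, namely $\td^{1/2}$ and $\td$.

We prove the following.

\begin{theorem}\label{thm:A}
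Let $X$ be a compact hyperk\"ahler manifold of complex dimension $2n$. Then
\[
 (-1)^n\int_X\ch_{2n}(X)\geq 0 .
\]
\end{theorem}
\begin{proof} See Theorem \ref{thm:milnor}. \end{proof}

Much of the recent progress on hyperk\"ahler manifolds of unknown type,
such as \cite{FWZ}, starts from a Lagrangian fibration supplied by the SYZ
theorem \cite{EM,OA}. This needs an isotropic class in $H^2(X,\Z)$. No
such class exists if $b_2=3$, and there may be none if $b_2=4$. The proof
of Theorem \ref{thm:A} uses no fibration, no monodromy group and no global
Torelli theorem, and it covers these cases.

The model for the proof is generic vanishing \cite{GL,Ha}. On an abelian
variety one can find the sign of an Euler characteristic by twisting with
the direct image of $\cO$ under multiplication by a large integer. A simple
hyperk\"ahler manifold has no self-maps of degree greater than one. We show
that, for suitable $X$, the direct images exist all the same. We say that
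$X$ has {\bf maximal Picard number} if divisor classes span $H^{1,1}(X)$.
Such manifolds occur in every deformation class.

\begin{theorem}\label{thm:B}
Let $X$ be a simple hyperk\"ahler manifold of dimension $2n$ with maximal
Picard number. For infinitely many primes $p$ there is an Azumaya algebra
$\cA_p$ of rank $p^{2n}$ on $X$, with the following properties.
\begin{description}
\item[(i)] It lifts the sheaf $F_*\cO$ from a reduction of $X$ modulo $p$,
where $F$ is the Frobenius map. Its generic fibre is a division algebra, and
$H^*(X,\cA_p)=H^*(X,\cO_X)$.
\item[(ii)] Let $B$ be a holomorphic bundle on $X$ which is hyperholomorphic
for some hyperk\"ahler metric on $X$. As $p\to\infty$,
\[
 h^i(X,B\otimes\cA_p)=O(p^{2n-1})\qquad\text{for } i\neq n,
\]
and
\[
 (-1)^n\int_X\ch_{2n}(B)=\lim_{p}\frac{h^n(X,B\otimes\cA_p)}{p^{2n}}\geq 0 .
\]
\end{description}
\end{theorem}
\begin{proof} See Theorems \ref{thm:lift} and \ref{thm:GV}. \end{proof}

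For $n=1$ the last inequality says that instanton numbers are
non-negative. It extends to all hyperholomorphic bundles for a very
general hyperk\"ahler metric (Corollary \ref{cor:general}), and it
restricts the classes of trianalytic subvarieties
(Corollary \ref{cor:triana}). When a Lagrangian fibration is available, the
same construction also treats the lower components of the Chern character.

\begin{theorem}\label{thm:C}
Let $X$ be a simple hyperk\"ahler manifold of dimension $2n$ with
$b_2(X)\geq 5$, and $\omega$ a K\"ahler class. Then
$(-1)^k\int_X\ch_{2k}(X)\,\omega^{2n-2k}\geq 0$ for $0\leq k\leq n$.
\end{theorem}
\begin{proof} See Theorem \ref{thm:fujiki}. \end{proof}

These results fall short of \eqref{eq:conj} in two respects: the
inequalities are not shown to be strict, and products of several Chern
characters are not treated.

The algebra $\cA_p$ is a quantization of the reduction of $X$, at a $p$-th
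root of unity. The idea of deforming $F_*\cO$ to an Azumaya algebra is that
of Bezrukavnikov and Kaledin \cite{BK}. They work in characteristic $p$,
with a symplectic form which is locally exact. Our form is locally
logarithmic, and the deformation goes to characteristic zero. The local
models are quantum tori at roots of unity \cite{DP}; for the analogy
between these and Weyl algebras in characteristic $p$, see \cite{Ko}. For
the asymptotic use of Frobenius direct images in characteristic $p$, see
\cite{IMW}. For rigid projectively hyperholomorphic bundles on manifolds of
type $K3^{[2]}$, constructed in a different way, see \cite{OG}. The analytic
input is Verbitsky's theory of hyperholomorphic bundles \cite{V-bun} and
his vanishing theorem \cite{V-van}.

\subsection{Contents}

\begin{itemize}
\item Section \ref{sec:hk} collects what we need from hyperk\"ahler
geometry. Its results are known.
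\item In Section \ref{sec:red} we reduce a manifold of maximal Picard number
modulo an ordinary prime. We show that the symplectic form of the reduction
is locally that of an algebraic torus.
\item Section \ref{sec:charts} is local algebra. Two quantum tori with the
same reduction are shown to be isomorphic, and the $p$-th power map is
lifted to a homomorphism from the units to the centre.
\item In Section \ref{sec:glue} we glue the quantum tori, identify the centre
of the result with $X$, and pass to the complex numbers.
\item In Section \ref{sec:GV} we prove the vanishing theorem and the
inequalities.
\end{itemize}

\section{Hyperk\"ahler manifolds}\label{sec:hk}

\subsection{Simple hyperk\"ahler manifolds}\label{sub:simple}

The facts in this subsection can be found in \cite{Bea,Hu}. A compact
hyperk\"ahler manifold $X$ is {\bf simple} if it is simply connected and
$H^{2,0}(X)$ is spanned by the holomorphic symplectic form $\sigma$. Any
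compact hyperk\"ahler manifold is finitely covered by a product of simple
ones and a torus.

Let $X$ be simple, of dimension $2n$. Then
$H^*(X,\cO_X)=\C[\bar\sigma]/(\bar\sigma^{n+1})$. Denote by $q$ the
Beauville--Bogomolov form. It is rational, and $q(\alpha,\omega)>0$ if
$\omega$ is K\"ahler and $\alpha$ is nef and non-zero. If
$\gamma\in H^{4k}(X)$ is a polynomial in the Chern classes of $X$, there is
a {\bf Fujiki constant} $C(\gamma)$ such that
\begin{equation}\label{eq:fujiki}
 \int_X\gamma\,\alpha^{2n-2k}=C(\gamma)\,q(\alpha)^{n-k}
 \qquad\text{for all }\alpha\in H^2(X).
\end{equation}
The pairing $H^1(T_X)\otimes H^1(\Omega^1_X)\to H^2(\cO_X)$ is perfect.

The {\bf period plane} of $X$ is the plane in $H^2(X,\R)$ spanned by the
real and imaginary parts of $\sigma$. The Picard number is maximal exactly
when this plane is rational, and then $X$ is projective. By the local
Torelli theorem, $X$ has arbitrarily small deformations with maximal Picard
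number.

\subsection{Hyperholomorphic bundles}

Each K\"ahler class $\omega$ on $X$ contains a unique hyperk\"ahler metric.
The unit quaternions $SU(2)$ then act on forms and on cohomology. A 2-form
is $SU(2)$-invariant if and only if it has type $(1,1)$ for every induced
complex structure. At each point such forms make up the Lie algebra
$\mathfrak{sp}(n)$. The Chern classes of $X$ are invariant. The harmonic
representative of a real $(1,1)$-class $\alpha$ is
\begin{equation}\label{eq:harmonic}
 t\omega+(\text{an invariant form}),\qquad t=q(\alpha,\omega)/q(\omega).
\end{equation}

\begin{definition}
A holomorphic bundle is {\bf hyperholomorphic} if it has a Hermitian metric
with $SU(2)$-invariant curvature. A {\bf tensor bundle} is a bundle
associated with $(T_X,\sigma)$ by a representation of $Sp(2n,\C)$.
\end{definition}

A tensor bundle is hyperholomorphic for every K\"ahler class. It is
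self-dual, and its Chern classes are polynomials in those of $X$. A stable
bundle with invariant $c_1$ and $c_2$ is hyperholomorphic
(\cite{V-bun}, Theorem 2.5).

The next two lemmas are due to Verbitsky \cite{V-bun,V-van}. We include
proofs, because we apply them to bundles whose slope is not the class of a
line bundle.

\begin{lemma}\label{lem:invariant}
Let $\Theta_0$ be the trace-free part of the curvature of a Hermitian
holomorphic bundle on $X$. Assume that $\Theta_0$ is primitive and that the
class of $\Tr(\Theta_0\wedge\Theta_0)$ is $SU(2)$-invariant. Then $\Theta_0$
is $SU(2)$-invariant.
\end{lemma}
\begin{proof}
Let $L$ be an induced complex structure. Write
$\Theta_0=\Theta'+\Theta''+\Theta'''$, where $\Theta'$ is primitive of type
$(1,1)$ for $L$, $\Theta''$ has type $(2,0)+(0,2)$, and $\Theta'''$ is a
multiple of $\omega_L$. By the Hodge--Riemann relations,
\[
 \int_X\Tr(\Theta_0\wedge\Theta_0)\,\omega_L^{2n-2}
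 =c\left(\|\Theta'\|^2-\|\Theta''\|^2-(2n-1)\|\Theta'''\|^2\right),
\]
where $c>0$ depends only on $n$. The left side does not depend on $L$. For
the original complex structure it equals $c\|\Theta_0\|^2$. Hence
$\Theta_0=\Theta'$ for every $L$.
\end{proof}

\begin{lemma}\label{lem:vanishing}
Let $E$ be a Hermitian holomorphic bundle on $X$, with curvature $\Theta$.
Assume that $\sqrt{-1}\,\Theta-t\omega\otimes\id$ is $SU(2)$-invariant for
some constant $t$. If $t>0$, then $H^i(X,E)=0$ for $i>n$. If $t<0$, then
$H^i(X,E)=0$ for $i<n$.
\end{lemma}
\begin{proof}
At a point, write $\omega=\sqrt{-1}\sum dz_a\wedge d\bar z_a$ and
$\Theta=\sum\Theta_{ab}\,dz_a\wedge d\bar z_b$. Since $X$ is Ricci-flat,
the Bochner formula for the $\bar\partial$-Laplacian on $E$-valued
$(0,i)$-forms reads
\[
 2\Delta=\nabla^*\nabla
 +2\sum_{a,b}\Theta_{ab}\,d\bar z_b\wedge\iota_{\partial/\partial\bar z_a}
 -\sum_a\Theta_{aa}.
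\]
The invariant part of the curvature contributes nothing to the last sum. In
the middle sum it acts through derivations from $\mathfrak{sp}(n)$, which
kill $\bar\sigma$. The part $t\omega$ contributes the scalar $2t(i-n)$. As
$\bar\sigma$ is parallel, we obtain
\[
 \Delta(\bar\sigma^j\wedge\eta)=\bar\sigma^j\wedge(\Delta\eta+2tj\,\eta).
\]
Multiplication by $\bar\sigma^j$ is an isomorphism from $(0,n-j)$-forms to
$(0,n+j)$-forms. A non-zero harmonic form in one of the stated degrees would
therefore produce a negative eigenvalue of $\Delta$.
\end{proof}

\section{Reduction modulo $p$}\label{sec:red}

From now until the end of Subsection \ref{sub:GV}, $X$ is a simple
hyperk\"ahler manifold of dimension $2n$ with maximal Picard number $\rho$.
Fix line bundles $L_1,\dots,L_\rho$ whose classes form a basis of
$H^{1,1}(X)$, with $H:=L_1$ very ample. Put $h=c_1(H)$.

\subsection{Ordinary primes}

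\begin{lemma}
The variety $X$ and the bundles $L_i$ are defined over a number field
$\Phi\subset\C$.
\end{lemma}
\begin{proof}
Spread them out to a smooth projective family over a smooth connected
$\overline\Q$-variety. Every complex fibre is a simple hyperk\"ahler manifold
on which the $c_1(L_i)$ span $H^1(\Omega^1)$. The Kodaira--Spencer classes
pair to zero with the $c_1(L_i)$, hence vanish. So the family is analytically
locally trivial, and a fibre over a $\overline\Q$-point is isomorphic to
$(X,L_1,\dots,L_\rho)$.
\end{proof}

Fix a prime $l>2b_2(X)$. Enlarge $\Phi$ so that its Galois group acts
trivially on $H^2(X,\Z_l(1))/l$. After inverting an integer in $\cO_\Phi$,
choose a smooth projective model $\cX$ of $X$, models of the $L_i$, and a
smooth relative divisor $D\subset\cX$ in $|H|$.

Consider primes $\mathfrak p$ of $\Phi$ with $\Phi_{\mathfrak p}=\Q_p$. They
have density one. For such a prime, put $\kk=\overline\F_p$, and let $Y$ be
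the fibre of $\cX$ over $\kk$.

\begin{proposition}\label{prop:primes}
For infinitely many such $\mathfrak p$, the prime $p$ is odd and the
following hold.
\begin{description}
\item[(i)] $H^*(Y,\cO_Y)=\kk[\eta]/(\eta^{n+1})$ with $\deg\eta=2$, and
$H^1(Y,H)=0$.
\item[(ii)] $H^0(\Omega^1_Y)=0$, and $H^0(\Omega^2_Y)$ is spanned by a closed
non-degenerate form $\sigma$.
\item[(iii)] The $c_1(L_i)$ form a basis of $H^1(\Omega^1_Y)$, and pairing
with them gives an isomorphism $H^1(T_Y)\to H^2(\cO_Y)^{\oplus\rho}$.
\item[(iv)] Frobenius acts non-trivially on $H^2(Y,\cO_Y)$.
\end{description}
\end{proposition}
\begin{proof}
Properties (i)--(iii) hold in characteristic zero, hence for large $p$. For
(iv) we use the argument of Ogus \cite{Og}; see also \cite{BZ}.

Put $b=b_2(X)$, and let $a$ be the trace of the geometric Frobenius at
$\mathfrak p$ on $H^2(X,\Q_l)$. By Deligne's theorem, $a$ is an integer with
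$|a|\leq bp$. By the choice of $\Phi$, we have $a\equiv bp\pmod l$. By
\cite{KM}, $a$ is also the trace of Frobenius on the crystalline $H^2$ of
the fibre over $\F_p$. For large $p$, crystalline cohomology is torsion-free
and the Hodge spectral sequence degenerates. Frobenius kills
$\mathrm{Fil}^1H^2_{dR}$, so $a \bmod p$ is its eigenvalue on $H^2(\cO)$.

If (iv) fails, then $a/p$ is an integer of absolute value at most $b$,
congruent to $b$ modulo $l$. Thus $a/p=b$. Suppose this happens for all but
finitely many of our primes. By Chebotarev's theorem, the semisimplification
of $H^2(X,\Q_l(1))$ is then trivial. Since $h^{2,0}(X)\neq0$, this
contradicts the Hodge--Tate decomposition \cite{Fa}.
\end{proof}

Fix a prime as in Proposition \ref{prop:primes}. Let $\zeta$ be a primitive
$p$-th root of unity, and put
\[
 R=W(\kk)[\zeta],\qquad \pi=\zeta-1 .
\]
Then $R$ is a complete discrete valuation ring with uniformizer $\pi$, and
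$pR=\pi^{p-1}R$. Write $\cX_R$ for the base change of $\cX$ to $R$.

\begin{lemma}\label{lem:rigid}
A flat lifting of $Y$ over $R/\pi^j$ to which all the $L_i$ extend is
isomorphic, as a lifting, to $\cX_R\otimes R/\pi^j$. The isomorphism is
unique.
\end{lemma}
\begin{proof}
Use induction on $j$. Extensions of the $L_i$ are unique, because
$H^1(\cO_Y)=0$. Two liftings which agree modulo $\pi^{j-1}$ differ by a
class $\xi\in H^1(T_Y)$. The obstructions to extending $L_i$ to them differ
by $\xi\cup c_1(L_i)$. By Proposition \ref{prop:primes}(iii), $\xi=0$.
Uniqueness follows from $H^0(T_Y)=0$.
\end{proof}

The lemma and its proof apply equally to liftings of $\cO_Y$ as a sheaf on
the \'etale site.

Let $Y'$ be the $\kk$-scheme $(Y,\cO_Y^p)$, and $F:Y\to Y'$ the Frobenius
map. It identifies the two \'etale sites. The $p$-th powers of the
transition functions of $L_i$ define a bundle $L_i'$ on $Y'$. Since $Y$ and
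the $L_i$ are defined over $\F_p$, there is an isomorphism over $\kk$
\begin{equation}\label{eq:twist}
 (Y',L_1',\dots,L_\rho')\cong(Y,L_1,\dots,L_\rho).
\end{equation}

\subsection{Logarithmic Darboux coordinates}

The form $\sigma$ defines a Poisson bracket on $\cO_Y$. Let $\cP$ be the
sheaf of vector fields preserving it, and $\cH\subset\cP$ the subsheaf of
Hamiltonian fields. Both are coherent $\cO_{Y'}$-modules. Contraction with
$\sigma$ identifies them with the sheaves of closed and of locally exact
1-forms. Denote the Cartier operator by $\Car$.

\begin{lemma}\label{lem:cartier}
We have $H^*(Y',\cH)=0$, and the map $H^1(\cP)\to H^1(T_Y)$ is an
isomorphism. After multiplying $\sigma$ by a constant, $\Car\sigma=\sigma$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:primes}(i) and (iv), Frobenius is bijective on
$H^*(\cO_Y)$. So $\cH\cong F_*\cO_Y/\cO_{Y'}$ has no cohomology.

Cartier's isomorphism $\cP/\cH\cong\Omega^1_{Y'}$ now gives
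$\dim H^1(\cP)=\rho$. The classes $c_1(L_i)$ are represented by cocycles of
closed forms. Hence $H^1(\cP)\to H^1(T_Y)\cong H^1(\Omega_Y^1)$ is
surjective, and therefore bijective.

The quotient of $\Omega^1_Y$ by the closed forms is the sheaf of locally
exact 2-forms. By the bijectivity just proved and by $H^0(\Omega^1_Y)=0$,
this sheaf has no global sections. Thus $\Car\sigma$ is a non-zero multiple
of $\sigma$. The operator $\Car$ is $p^{-1}$-linear and $\kk$ is
algebraically closed, so we can rescale $\sigma$ as required.
\end{proof}

We keep this normalization of $\sigma$.

\begin{definition}
Let $U=\Spec A$ be \'etale over $Y$. Units $x_1,\dots,x_{2n}\in A^\times$ are
{\bf Darboux coordinates} if $\sigma$ is equal on $U$ to
\[
 \sigma_x:=\sum_{i=1}^n\frac{dx_i}{x_i}\wedge\frac{dx_{n+i}}{x_{n+i}} .
\]
\end{definition}

Since $\sigma$ is non-degenerate, the $x_i$ are \'etale coordinates. So the
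monomials $x^I$, $I\in\{0,\dots,p-1\}^{2n}$, form a basis of $A$ over $A^p$.

\begin{lemma}\label{lem:darboux}
Every closed point of $Y$ has an \'etale neighbourhood with Darboux
coordinates.
\end{lemma}
\begin{proof}
Choose local parameters $t_i$ such that $\sigma=\sum dt_i\wedge dt_{n+i}$ at
the point. Give $t_i$ and $dt_i$ weight one. We first solve the problem in
$\kk[[t]]$, starting from $x_i=1+t_i$.

Suppose that the lowest homogeneous term $\tau$ of $\sigma-\sigma_x$ has
weight $w\geq3$. The form $\sigma-\sigma_x$ is closed and fixed by $\Car$,
and $\Car$ divides weights by $p$. Hence $\Car\tau=0$, so $\tau$ is exact:
\[
 \tau=d\sum_{i=1}^n(f_i\,dt_{n+i}-f_{n+i}\,dt_i),
\]
with $f_i$ homogeneous of degree $w-1$. Replacing $x_i$ by $(1+f_i)x_i$
raises the weight of $\sigma-\sigma_x$. In the limit we get a formal
solution.

Write $x_i=\sum_Ia_{iI}^p\,t^I$, so that $dx_i=\sum_Ia_{iI}^p\,d(t^I)$. After
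clearing denominators, $\sigma=\sigma_x$ is a system of polynomial equations
in the $a_{iI}$ over the local ring of $Y$. By Artin approximation \cite{Ar}
it has a solution in the henselization which agrees with the formal one at
the closed point.
\end{proof}

\section{Quantum charts}\label{sec:charts}

\subsection{Definition}

Let $x_1,\dots,x_{2n}$ be Darboux coordinates on $U=\Spec A$. Let
$(\eps_{ij})$ be the standard alternating matrix, with $\eps_{i,n+i}=1$. We
fix the sign of the Poisson bracket by $\{x_i,x_j\}=\eps_{ij}x_ix_j$.

The derivations $D_i=x_i^{-1}\{x_i,\cdot\}$ commute and are $A^p$-linear.
The derivation $D_i$ multiplies $x^I$ by $\sum_j\eps_{ij}I_j\in\F_p$. For
$I\neq0$ at least one of these scalars is non-zero. Consequently:
\begin{equation}\label{eq:koszul}
\begin{minipage}[c]{0.82\linewidth}
every cocycle in the Koszul complex of $D_1,\dots,D_{2n}$ on $A$ is the sum
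of a coboundary and a cochain with values in $A^p$; also,
$A^p\cap D_j(A)=0$ for each $j$.
\end{minipage}
\end{equation}
A vector field $\xi$ with $\xi(x_i)=f_ix_i$ lies in $\cP$ if and only if
$D_if_j=D_jf_i$ for all $i,j$. It lies in $\cH$ if and only if $f_i=D_if$
for some $f\in A$.

The ring $A^p$ is \'etale over $\kk[u_1^{\pm1},\dots,u_{2n}^{\pm1}]$, where
$u_i=x_i^p$. Let $Z$ be its unique $\pi$-adically complete lifting which is
\'etale over $R[u_1^{\pm1},\dots,u_{2n}^{\pm1}]$ modulo every power of $\pi$.

\begin{definition}
The {\bf quantum chart} on $U$ attached to $x_1,\dots,x_{2n}$ is the
$Z$-algebra $Q$ with generators $X_1,\dots,X_{2n}$ and relations
\[
 X_i^p=u_i,\qquad X_iX_j=\zeta^{\eps_{ij}}X_jX_i .
\]
An {\bf isomorphism} of two quantum charts on $U$ is an isomorphism of
$R$-algebras which induces the identity on $Q/\pi Q=A$.
\end{definition}

The algebra $Q$ is free over $Z$, with basis $X^I$. The reduction of
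$(ab-ba)/\pi$ is the Poisson bracket of the reductions of $a$ and $b$. The
algebra $Q[1/p]$ is a tensor product of $n$ symbol algebras, so it is Azumaya
over $Z[1/p]$. For a unit $a$ we write $\Ad(a)$ for the map
$y\mapsto aya^{-1}$.

\begin{lemma}\label{lem:centre}
If $a\in Q$ is central modulo $\pi^{N+1}$, then $a\in Z+\pi^NQ$. In
particular, $Z$ is the centre of $Q$.
\end{lemma}
\begin{proof}
The operators $\Ad(X_i)$ are diagonal in the basis $X^I$. If $I\neq0$, one
of them multiplies $X^I$ by a primitive $p$-th root of unity $\zeta'$, and
$\zeta'-1$ is a uniformizer of $R$.
\end{proof}

Thus isomorphisms preserve $Z$. \'Etale algebras lift uniquely, so charts and
their isomorphisms restrict to any affine scheme \'etale over $U$.

\subsection{Isomorphisms of quantum charts}

\begin{proposition}\label{prop:lifting}
Let $Q$ be a quantum chart on $U$, and let $x_1,\dots,x_{2n}$ be any Darboux
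coordinates on $U$, not necessarily those which define $Q$. Let $m\geq1$, and
let $V_i\in Q$ be lifts of the $x_i$ such that
\[
 V_iV_j\equiv\zeta^{\eps_{ij}}V_jV_i\pmod{\pi^{m+1}} .
\]
Then there are $V_i'\equiv V_i\pmod{\pi^m}$ with
$V_i'V_j'=\zeta^{\eps_{ij}}V_j'V_i'$.
\end{proposition}
\begin{proof}
It suffices to make the relations hold modulo $\pi^{m+2}$ without changing
the $V_i$ modulo $\pi^m$. One can then iterate and pass to the limit. Put
$\Ad_i=\Ad(V_i)$. Modulo $\pi^2$ this operator is $\id+\pi D_i$, where $D_i$
is formed from the coordinates $x_i$. Write
\[
 V_iV_j=\zeta^{\eps_{ij}}c_{ij}V_jV_i,\qquad c_{ij}=1+\pi^{m+1}\tilde\beta_{ij}.
\]
The reductions $\beta_{ij}\in A$ of the $\tilde\beta_{ij}$ form an
alternating matrix.

{\bf Step 1.} Reverse the order of $V_iV_jV_k$ in the two possible ways. This
gives
\[
 c_{ij}\,\Ad_j(c_{ik})\,c_{jk}=\Ad_i(c_{jk})\,c_{ik}\,\Ad_k(c_{ij}).
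\]
Modulo $\pi^{m+3}$ it says that
$D_i\beta_{jk}-D_j\beta_{ik}+D_k\beta_{ij}=0$. So $\beta$ is a Koszul
2-cocycle.

Two elements of $1+\pi^mQ$ commute modulo $\pi^{2m+1}$, and $2m+1\geq m+2$.
Therefore
\begin{equation}\label{eq:change}
 V_i\mapsto(1+\pi^mf_i)V_i\quad\text{changes $\beta_{ij}$ by }
 D_if_j-D_jf_i .
\end{equation}
By \eqref{eq:koszul} we may assume that $\beta_{ij}\in A^p$. We claim that
then $\beta_{ij}=0$.

{\bf Step 2.} Lift $\beta_{ij}$ to $z_{ij}\in Z$, and put
$\lambda=\zeta^{\eps_{ij}}(1+\pi^{m+1}z_{ij})$. Then
$\Ad_i(V_j)=\lambda V_j+\pi^{m+2}e$ for some $e\in Q$. Since $\lambda$ is
central,
\[
 \Ad_i^p(V_j)=\lambda^pV_j+\pi^{m+2}\sum_{s=0}^{p-1}\lambda^{p-1-s}\Ad_i^s(e).
\]
The operator $\sum_s\lambda^{p-1-s}\Ad_i^s$ is congruent to
$(\Ad_i-\lambda)^{p-1}$ modulo $p$. Hence it is divisible by $\pi^{p-1}$.
Expanding $\lambda^p$, we find
\begin{equation}\label{eq:adp}
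 \Ad(V_i^p)(V_j)\equiv(1+p\pi^{m+1}z_{ij})V_j\pmod{\pi^{m+p+1}} .
\end{equation}

{\bf Step 3.} By Nakayama's lemma, the monomials $V^I$ form a basis of $Q$
over $Z$. The element $p\pi^{m+1}$ is a unit multiple of $\pi^{m+p}$. So
\eqref{eq:adp} shows that $V_i^p$ is central modulo $\pi^{m+p}$. By
Lemma \ref{lem:centre},
\[
 V_i^p=z(1+\pi^{m+p-1}g),\qquad z\in Z^\times,\ g\in Q .
\]
Let $\bar g\in A$ be the reduction of $g$. Then
$\pi^{-m-p}\bigl(\Ad(V_i^p)(V_j)-V_j\bigr)$ reduces to
$\{\bar g,x_j\}=-x_jD_j\bar g$. Comparing with \eqref{eq:adp}, we obtain
$\beta_{ij}\in A^p\cap D_j(A)=0$.
\end{proof}

For $m\geq1$, let $G_m$ be the group of automorphisms of a chart $Q$ which
are the identity modulo $\pi^m$. The {\bf symbol} of $g\in G_m$ is the
reduction of $(g-\id)/\pi^m$. It is a derivation of $A$. It lies in $\cP(U)$,
because $g$ preserves the operation $(ab-ba)/\pi$. The symbol does not change
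when $g$ is conjugated by an isomorphism of charts.

\begin{corollary}\label{cor:iso}
Any two quantum charts on $U$ are isomorphic. The symbol gives an isomorphism
$G_m/G_{m+1}\cong\cP(U)$.
\end{corollary}
\begin{proof}
Let $Q_1$ be the chart attached to $x_1,\dots,x_{2n}$, with generators $X_i$,
and let $Q_2$ be another chart. Arbitrary lifts of the $x_i$ to $Q_2$ satisfy
the hypothesis of Proposition \ref{prop:lifting} with $m=1$. We obtain lifts
$V_i'$ which satisfy the relations exactly. Their $p$-th powers commute with
all the $V_j'$, hence are central. By \'etaleness, $u_i\mapsto (V_i')^p$
extends to an isomorphism of the centres which lifts the identity of $A^p$.
Together with $X_i\mapsto V_i'$, this defines an isomorphism $Q_1\to Q_2$.

The symbol is a homomorphism with kernel $G_{m+1}$. Let $\xi\in\cP(U)$, with
$\xi(x_i)=f_ix_i$, and lift $f_i$ to $\tilde f_i\in Q_1$. By
\eqref{eq:change}, the elements $(1+\pi^m\tilde f_i)X_i$ satisfy the
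relations modulo $\pi^{m+2}$. By Proposition \ref{prop:lifting} they are
congruent modulo $\pi^{m+1}$ to an exact solution $V_i'$. We have
$(V_i')^p\equiv u_i$ modulo $\pi^{m+1}$. So the automorphism
$X_i\mapsto V_i'$ is the identity on $Z/\pi^{m+1}$. It lies in $G_m$ and has
symbol $\xi$.
\end{proof}

\subsection{A lifting of the $p$-th power map}

Let $\tr:Q\to Z$ be the coefficient of $1$ in the basis $X^I$. It equals
$p^{-2n}$ times the trace of left multiplication, so it commutes with
isomorphisms. For $m\geq2$, the series $\log$ and $\exp$ give inverse
bijections between $1+\pi^mQ$ and $\pi^mQ$, and
$\log(1+\pi^mf)\equiv\pi^mf$ modulo $\pi^{m+1}$. Since $p$ is odd, they are
defined on $1+pQ$ and $pQ$.

\begin{proposition}\label{prop:norm}
There is a homomorphism $\nu:Q^\times\to Z^\times$, compatible with
isomorphisms and restrictions, such that $\nu(a)\equiv a^p\pmod p$ and
$\nu(X_i)=u_i$. For $m\geq2$ it satisfies
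\begin{equation}\label{eq:norm}
 \nu(1+\pi^mf)\equiv1+p\pi^m\tr f\pmod{p\pi^{m+1}} .
\end{equation}
\end{proposition}
\begin{proof}
For $a\in Q^\times$ we have $\Ad(a)\equiv\id$ modulo $\pi$, hence
$\Ad(a^p)\equiv\id$ modulo $\pi^p$. By Lemma \ref{lem:centre}, $a^p=zy$ with
$z\in Z^\times$ and $y\in1+pQ$. Put
\[
 \nu(a)=z\exp(\tr\log y).
\]
This does not depend on the factorization. For $a\in1+\pi^2Q$ we can take
$z=1$, and get $\nu(a)=\exp(p\tr\log a)$. All the stated properties except
multiplicativity follow.

Let $N(a)\in Z^\times$ be the determinant of left multiplication by $a$. Then
$\nu(a)^{p^{2n}}=N(a)^p$. So $r=\nu(ab)\nu(a)^{-1}\nu(b)^{-1}$ has finite
order. Modulo $\pi^2$, the group commutator of $a$ and $b$ is central, and
its $p$-th power is $1$. Since $p$ is odd, this gives
$(ab)^p\equiv a^pb^p$ modulo $\pi^2$. Hence $r\in1+\pi^2Z$. The logarithm
shows that this group is torsion-free, so $r=1$.
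\end{proof}

\begin{corollary}\label{cor:kappa}
There is an $\cO_{Y'}$-linear surjection $\kappa:\cP\to T_{Y'}$ with kernel
$\cH$ and the following property. If $m\geq2$ and $g\in G_m$ has symbol
$\xi$, then
\[
 g|_Z\equiv\id+p\pi^m\kappa(\xi)\pmod{p\pi^{m+1}} .
\]
\end{corollary}
\begin{proof}
Write $g(X_i)=(1+\pi^m\tilde f_i)X_i$, and let $f_i$ be the reduction of
$\tilde f_i$. Then
\[
 g(u_i)=\nu(g(X_i))\equiv(1+p\pi^m\tr\tilde f_i)\,u_i\pmod{p\pi^{m+1}} .
\]
By \eqref{eq:koszul}, $f_i=D_if+c_i$ with $c_i\in A^p$, and $c_i$ is the
reduction of $\tr\tilde f_i$. By \'etaleness, the congruence in the
statement holds with
\[
 \kappa(\xi)=\sum_i c_iu_i\,\partial/\partial u_i .
\]
This map is linear and surjective, with kernel $\cH$. It is characterized by
the congruence, so by Corollary \ref{cor:iso} it does not depend on the
coordinates.
\end{proof}

\section{Lifting the Frobenius direct image}\label{sec:glue}

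\subsection{Gluing the charts}

By Lemma \ref{lem:darboux}, $Y$ has a finite \'etale covering by affine
schemes $U_a$ with quantum charts $Q_a$. We may assume that each $L_i$ is
trivial on each $U_a$. The fibre products $U_{ab}$, $U_{abc},\dots$ over $Y$
are affine, so this covering computes the cohomology of coherent sheaves on
$Y$ and on $Y'$.

By a {\bf gluing datum} we mean a collection of isomorphisms of charts
\[
 g_{ab}:Q_b|_{U_{ab}}\longrightarrow Q_a|_{U_{ab}},
\]
together with units $\gamma^i_{ab}\in Q_a|_{U_{ab}}$ lifting the transition
functions of $L_i$, for $i=1,\dots,\rho$. Such data exist by
Corollary \ref{cor:iso}. Consider the equations
\begin{align}
 g_{ab}\,g_{bc}&=g_{ac},\label{eq:g}\\
 \gamma^i_{ab}\;g_{ab}(\gamma^i_{bc})&=\gamma^i_{ac}\label{eq:gamma}
\end{align}
on the $U_{abc}$. Every gluing datum satisfies them modulo $\pi$.

\begin{proposition}\label{prop:glue}
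There is a gluing datum which satisfies \eqref{eq:g} and \eqref{eq:gamma}.
\end{proposition}
\begin{proof}
Suppose that both equations hold modulo $\pi^m$, where $m\geq1$. We make them
hold modulo $\pi^{m+1}$ without changing the datum modulo $\pi^m$. The
proposition then follows by passing to the limit.

The symbols of the automorphisms $g_{ab}g_{bc}g_{ac}^{-1}\in G_m$ form a
\v Cech 2-cocycle $o$ with values in $\cP$. Steps 1 and 2 show that its class
$[o]$ is zero.

{\bf Step 1: $m=1$.} Let $\tau_a$ be the anti-automorphism of $Q_a$ which
fixes $W(\kk)$ and the generators $X_i$, sends $\zeta$ to $\zeta^{-1}$, and
is the identity modulo $\pi$. It exists on the centre by \'etaleness, and it
respects the defining relations. The maps $\tau_ag_{ab}\tau_b^{-1}$ are again
isomorphisms of charts. Since $\tau_a(\pi)\equiv-\pi$ modulo $\pi^2$, their
cocycle is $-o$. On the other hand, they differ from the $g_{ab}$ by elements
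of $G_1$, so their cocycle is cohomologous to $o$. As $p$ is odd, $[o]=0$.

{\bf Step 2: $m\geq2$.} By Corollary \ref{cor:kappa}, the $g_{ab}$ glue the
centres of the $Q_a$, taken modulo $p\pi^m$, into a flat lifting of $Y'$. The
obstruction to extending this lifting over $R/p\pi^{m+1}$ is
$\kappa[o]\in H^2(T_{Y'})$.

By Proposition \ref{prop:norm}, the units $\nu(\gamma^i_{ab})$ form a cocycle
modulo $p\pi^m$. So every $L_i'$ extends to this lifting. By
\eqref{eq:twist} and Lemma \ref{lem:rigid}, the lifting is
$\cX_R\otimes R/p\pi^m$. It therefore extends, and $\kappa[o]=0$. Since
$H^2(\cH)=0$ by Lemma \ref{lem:cartier}, we get $[o]=0$.

{\bf Step 3.} By Corollary \ref{cor:iso}, we can now correct the $g_{ab}$ by
elements of $G_m$ so that \eqref{eq:g} holds modulo $\pi^{m+1}$. Write
\[
 \gamma^i_{ab}\;g_{ab}(\gamma^i_{bc})\,(\gamma^i_{ac})^{-1}=1+\pi^me^i_{abc}.
\]
These elements are central modulo $\pi^{m+1}$. Hence the reduction of $e^i$
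is a 2-cocycle with values in $\cO_Y$.

Let $\xi$ be a 1-cocycle with values in $\cP$. Compose each $g_{ab}$ with an
element of $G_m$ whose symbol is $\xi_{ab}$. This preserves \eqref{eq:g}
modulo $\pi^{m+1}$. It adds $\xi_{ab}(\gamma^i_{bc})/\gamma^i_{bc}$ to the
reduction of $e^i_{abc}$, so it changes $[e^i]$ by $[\xi]\cup c_1(L_i)$. By
Lemma \ref{lem:cartier} and Proposition \ref{prop:primes}(iii), we can choose
$\xi$ so that all the classes $[e^i]$ become zero. Multiplying the
$\gamma^i_{ab}$ by suitable units congruent to $1$ modulo $\pi^m$, we obtain
\eqref{eq:gamma} modulo $\pi^{m+1}$.
\end{proof}

\subsection{The Azumaya algebra in characteristic zero}

We identify $Y'$ with the special fibre of $\cX_R$ by \eqref{eq:twist}. Let
$K$ be the fraction field of $R$. Both $\overline K$ and $\C$ are
algebraically closed extensions of $\Phi$ with the cardinality of the
continuum. Fix an isomorphism between them over $\Phi$. It identifies the
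geometric generic fibre of $\cX_R$ with $X$.

\begin{theorem}\label{thm:lift}
On $\cX_R$ there are an algebra $\cA$ and a right $\cA$-module $\cM$, both
locally free of rank $p^{2n}$ over $\cO$, whose special fibres are $F_*\cO_Y$
and $F_*H$. Their restrictions $\cA_p$ and $\cM_p$ to $X$ have the following
properties.
\begin{description}
\item[(i)] $\cA_p$ is an Azumaya algebra whose generic fibre is a division
algebra.
\item[(ii)] $H^*(X,\cA_p)=H^*(X,\cO_X)$.
\item[(iii)] In $H^*(X,\Q)$ we have
\[
 \ch(\cA_p)\td(X)=p^{2n}\sum_{j=0}^np^{-2j}\td_{2j}(X),\qquad
 \ch(\cM_p)=e^{h/p}\ch(\cA_p).
\]
\end{description}
\end{theorem}
\begin{proof}
Take the gluing datum of Proposition \ref{prop:glue}. The $g_{ab}$ define an
\'etale sheaf of algebras lifting $\cO_Y$. The $\gamma^1_{ab}$ define a
locally free right module of rank one over it, which lifts $H$. The centre of
the algebra lifts $Y'$, and the cocycles $\nu(\gamma^i_{ab})$ lift the
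$L_i'$. By Lemma \ref{lem:rigid}, the centre is the structure sheaf of the
formal completion of $\cX_R$. \'Etale descent and Grothendieck's existence
theorem now give $\cA$ and $\cM$.

(i) The cokernel of $\cA\otimes\cA^{op}\to\End_\cO(\cA)$ is killed by a power
of $p$, because this is so on each chart. Hence $\cA_p$ is Azumaya. Let $R'$
be the ring of integers in a finite extension of $K$, with uniformizer
$\pi'$. The local ring of $\cX_{R'}$ at the generic point of the special
fibre is a discrete valuation ring with uniformizer $\pi'$. The stalk of
$\cA\otimes_RR'$ is free over this ring, and its reduction modulo $\pi'$ is
the field $\kk(Y)$. So this stalk has no zero divisors. Taking the union over
all $R'$, we see that the generic fibre of $\cA_p$ has none.

(ii) The sheaf $\cO_X$ is a direct summand of $\cA_p$. By semicontinuity,
$h^i(\cA_p)\leq h^i(\cO_Y)=h^i(\cO_X)$.

(iii) By smooth proper base change, it suffices to check the formulas in the
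$l$-adic cohomology of the special fibre. Let $y$ be a polynomial of
codimension $j$ in $h$ and the Chern classes of $Y$. Then $F^*y=p^jy$, so
$F_*y=p^{2n-j}y$. Now apply the Grothendieck--Riemann--Roch theorem to $F$.
\end{proof}

\section{Generic vanishing and Chern characters}\label{sec:GV}

\subsection{The vanishing theorem}\label{sub:GV}

From now on $p$ runs through the primes given by
Proposition \ref{prop:primes}. The bundle $\cM_p$ plays the role of a $p$-th
root of $H$.

\begin{proposition}\label{prop:twisted}
Let $\omega$ be a K\"ahler class on $X$, $B$ a bundle which is
hyperholomorphic for $\omega$, and $N$ a line bundle. Put $\mu=h/p+c_1(N)$.
Then $H^i(X,B\otimes\cM_p\otimes N)$ vanishes for $i>n$ if
$q(\mu,\omega)>0$, and for $i<n$ if $q(\mu,\omega)<0$.
\end{proposition}
\begin{proof}
Locally on $X$ we can write $\cA_p=\End(S)$ and $\cM_p=S'\otimes S^*$, with
$S$ and $S'$ of rank $p^n$. The projective bundles $\PP(S)$ and $\PP(S')$ are
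defined globally. They correspond to the Azumaya algebras $\cA_p$ and
$\End_{\cA_p}(\cM_p)$. The generic fibres of these algebras are isomorphic
division algebras. So neither of the two principal $PGL(p^n)$-bundles has a
meromorphic reduction to a proper parabolic subgroup, and both are stable
with respect to $\omega$.

A stable principal bundle on a compact K\"ahler manifold has a
Hermite--Einstein connection \cite{RS,AB}. Take the tensor product of the two
connections, and give $\det\cM_p$ a metric with harmonic curvature. We obtain
a Hermitian metric on $\cM_p$ whose curvature has harmonic trace and
primitive trace-free part $\Theta_0$.

By Theorem \ref{thm:lift}(iii),
\[
 p^{-2n}e^{-h/p}\ch(\cM_p)=1-\tfrac1{12}(1-p^{-2})\,c_2(X)+\cdots .
\]
Thus $c_1(\cM_p)/p^{2n}=h/p$, and the class of $\Tr(\Theta_0\wedge\Theta_0)$
is a multiple of $c_2(X)$. By Lemma \ref{lem:invariant}, $\Theta_0$ is
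$SU(2)$-invariant. Give $N$ a metric with harmonic curvature. By
\eqref{eq:harmonic}, Lemma \ref{lem:vanishing} applies to
$B\otimes\cM_p\otimes N$, with $t$ a positive multiple of $q(\mu,\omega)$.
\end{proof}

Next we show that $\cA_p$ and $\cM_p$ differ by a sheaf with little
cohomology.

\begin{lemma}\label{lem:small}
There are exact sequences
\[
 0\longrightarrow\cA_p\longrightarrow\cM_p\longrightarrow\cC_p\longrightarrow0
\]
such that $h^i(X,B\otimes\cC_p)=O(p^{2n-1})$ for every fixed vector bundle
$B$ and every $i$.
\end{lemma}
\begin{proof}
Let $D_\kk\subset Y$ be the reduction of the divisor $D$. Since
$H^1(Y,H)=0$, the section of $H$ which defines $D_\kk$ lifts to a section of
$\cM$. This gives a map $\cA\to\cM$ which is injective on the special fibre.
So the map is injective, and its cokernel is flat over $R$, with special
fibre $F_*(H|_{D_\kk})$. Let $\cC_p$ be the restriction of the cokernel to
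$X$.

Fix $a\geq1$. By semicontinuity and the projection formula,
\[
 h^i(X,\cC_p\otimes H^{-a})\leq h^i(D_\kk,H^{1-ap}).
\]
Apply Serre duality and relative Serre vanishing to $D$. For all $m$ beyond a
bound independent of $p$, the bundle $H^{-m}$ on $D_\kk$ has cohomology only
in the top degree. Its dimension is then given by a fixed polynomial in $m$
of degree $2n-1$. This proves the estimate for $B=H^{-a}$.

For general $B$, choose a resolution $\cdots\to P_1\to P_0\to B\to0$ by
finite sums of negative powers of $H$. It is locally split, so it stays exact
after tensoring with $\cC_p$. Hence
$h^i(B\otimes\cC_p)\leq\sum_{r=0}^{2n}h^{i+r}(P_r\otimes\cC_p)$.
\end{proof}

\begin{theorem}\label{thm:GV}
Let $X$ be a simple hyperk\"ahler manifold of dimension $2n$ with maximal
Picard number, and $B$ a bundle which is hyperholomorphic for some K\"ahler
class. Then $h^i(X,B\otimes\cA_p)=O(p^{2n-1})$ for $i\neq n$, and
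\[
 (-1)^n\int_X\ch_{2n}(B)=\lim_p\frac{h^n(X,B\otimes\cA_p)}{p^{2n}}\geq0 .
\]
\end{theorem}
\begin{proof}
The class $h$ pairs positively with every K\"ahler class. By
Proposition \ref{prop:twisted}, $H^i(B\otimes\cM_p)=0$ for $i>n$. For these
$i$, Lemma \ref{lem:small} gives
\[
 h^i(B\otimes\cA_p)\leq h^{i-1}(B\otimes\cC_p)=O(p^{2n-1}).
\]
The same holds for the hyperholomorphic bundle $B^*$. The trace form
identifies $\cA_p$ with its dual, so Serre duality gives the estimate for
$i<n$. Therefore
\[
 \chi(B\otimes\cA_p)=(-1)^nh^n(B\otimes\cA_p)+O(p^{2n-1}).
\]
On the other hand, Riemann--Roch and Theorem \ref{thm:lift}(iii) give
\[
 \chi(B\otimes\cA_p)=p^{2n}\int_X\ch_{2n}(B)+O(p^{2n-2}).
\]
Divide by $p^{2n}$ and let $p\to\infty$.
\end{proof}

\subsection{Other metrics, and trianalytic subvarieties}

The assumption on the Picard number can often be met by deforming the bundle.
For a hyperk\"ahler structure, let $P\subset H^2(X,\R)$ denote the span of
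$\omega_I,\omega_J,\omega_K$.

\begin{corollary}\label{cor:general}
Let $B$ be a stable hyperholomorphic bundle on a simple hyperk\"ahler
manifold $X$ of dimension $2n$. Let $V\subset H^2(X,\R)$ be a rational
subspace containing $P$. Assume that $c_1(B)$ and $c_2(B)$ remain
$SU(2)$-invariant for all nearby hyperk\"ahler structures whose 3-plane lies
in $V$. Then $(-1)^n\int_X\ch_{2n}(B)\geq0$.

In particular, for a very general hyperk\"ahler structure this inequality
holds for all hyperholomorphic bundles.
\end{corollary}
\begin{proof}
Choose a rational class $\alpha\in V$ close to $\omega_I$. Its
$(1,1)$-component is a K\"ahler class close to $\omega_I$. Stability is an
open condition on the K\"ahler class, so $B$ is still stable. It is therefore
hyperholomorphic for the new structure, whose 3-plane is
$\langle\alpha,\omega_J,\omega_K\rangle$. Its connection is irreducible, so
$B$ is stable for all the new induced complex structures.

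Pass to the induced structure near $J$ whose period plane is
$\langle\alpha,\omega_K\rangle$. Repeat the argument with a rational class
$\beta\in V$ close to $\omega_J$. The resulting hyperk\"ahler structure
induces a complex structure with the rational period plane
$\langle\alpha,\beta\rangle$. There Theorem \ref{thm:GV} applies.

The invariance of a given rational class is a real analytic condition on the
hyperk\"ahler structure. So for a very general structure we can take
$V=H^2(X,\R)$. Finally, a hyperholomorphic bundle is a direct sum of stable
ones.
\end{proof}

A closed subset $W\subset X$ is {\bf trianalytic} if it is analytic for every
induced complex structure. Its normalization $\widetilde W$ is a compact
hyperk\"ahler manifold, immersed in $X$ as a totally geodesic submanifold
\cite{V-des}.

\begin{corollary}\label{cor:triana}
Let $X$ be simple, with maximal Picard number. Let $W\subset X$ be a
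trianalytic subvariety of dimension $2m$, with $\widetilde W$ simple. Then
\[
 (-1)^m\int_W\ch_{2m}(X)\geq(-1)^m\int_{\widetilde W}\ch_{2m}(\widetilde W)\geq0 .
\]
\end{corollary}
\begin{proof}
The period plane of $\widetilde W$ is the pull-back of that of $X$, hence
rational. The pull-back of $T_X$ is the parallel direct sum of
$T_{\widetilde W}$ and the normal bundle. Apply Theorem \ref{thm:GV} on
$\widetilde W$ to each summand.
\end{proof}

\subsection{The lower Chern characters}

Only this subsection uses the SYZ theorem. We need it in the following form:
a simple hyperk\"ahler manifold with $b_2\geq5$ has a deformation which
carries a Lagrangian fibration \cite{EM,OA}. We also use Matsushita's theorem
\cite{Ma}: a Lagrangian fibration persists under all small deformations on
which the pull-back of an ample class from the base stays of type $(1,1)$.

\begin{theorem}\label{thm:fujiki}
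Let $X$ be a simple hyperk\"ahler manifold of dimension $2n$ with
$b_2(X)\geq5$, and $B$ a tensor bundle. Then $(-1)^kC(\ch_{2k}(B))\geq0$ for
$0\leq k\leq n$.
\end{theorem}
\begin{proof}
Fujiki constants are deformation invariant. Rational planes are dense among
the positive planes orthogonal to a given rational class. By the two theorems
just quoted, we may thus assume that $X$ has maximal Picard number and a
Lagrangian fibration. Composing it with a finite map, we get a surjection
$f:X\to\PP^n$. The class $\ell=c_1(f^*\cO(1))$ is nef, with $q(\ell)=0$ and
$q(h,\ell)>0$.

Take $p>q(h)/q(h,\ell)$. For every $m\geq1$, the class $h/p-m\ell$ pairs
negatively with $h$, and positively with the ample class $h+t\ell$ for
$t\gg0$. The bundle $B$ is hyperholomorphic for both of these classes. Put
$E=Rf_*(B\otimes\cM_p)$. By Proposition \ref{prop:twisted},
\[
 H^i(\PP^n,E(-m))=0\qquad\text{for } i\neq n,\ m\geq1 .
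\]

Let $\cK$ be the derived dual of $E$. By Serre duality, $H^i(\cK(j))=0$ for
$i\neq0$ and $j\geq-n$. Taking $j\gg0$ shows that $\cK$ is a sheaf. This
sheaf is $0$-regular in the sense of Castelnuovo--Mumford. So is its
restriction to a general linear subspace $\PP^k$, which therefore has no
higher cohomology. The Koszul resolution of this restriction and Serre
duality give
\begin{equation}\label{eq:restr}
 0\leq\chi(\cK|_{\PP^k})
 =(-1)^n\int_X\ch(B)\ch(\cM_p)\td(X)\,e^{-(n+1)\ell}(1-e^\ell)^{n-k}.
\end{equation}

Expand the right side using Theorem \ref{thm:lift}(iii). It becomes a
combination, with coefficients independent of $p$, of the terms
\[
 p^{2n-2j-r}\int_X\ch_{2a}(B)\td_{2j}(X)\,h^r\ell^s,\qquad s\geq n-k .
\]
By \eqref{eq:fujiki} and $q(\ell)=0$, such a term vanishes unless $r\geq s$.
The highest possible power of $p$ is therefore $p^{n+k}$. It occurs only for
$j=0$, $r=s=n-k$ and $a=k$. Its coefficient is
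\[
 \frac{(-1)^k}{(n-k)!}\int_X\ch_{2k}(B)\,h^{n-k}\ell^{n-k}.
\]
By \eqref{eq:fujiki}, this is a positive multiple of $(-1)^kC(\ch_{2k}(B))$.
It is non-negative, because \eqref{eq:restr} holds for infinitely many $p$.
\end{proof}

\subsection{The Milnor genus}

\begin{theorem}\label{thm:milnor}
Let $X$ be a compact hyperk\"ahler manifold of complex dimension $2n>0$. Then
$(-1)^n\int_X\ch_{2n}(X)\geq0$. If $X$ is simple, then
$(-1)^n\int_X\ch_{2n}(B)\geq0$ for every tensor bundle $B$.
\end{theorem}
\begin{proof}
Let $X$ be simple. The integral is a Chern number of $X$, so it is
deformation invariant. By Subsection \ref{sub:simple} we may assume that $X$
has maximal Picard number. Then Theorem \ref{thm:GV} applies.

In general, a finite \'etale covering multiplies the integral by its degree.
So we may assume that $X$ is a product of simple manifolds and a torus. If
$X$ is a torus, then $\ch_{2n}(X)=0$. If $X$ has at least two factors of
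positive dimension, then $\ch_{2n}(X)$ is a sum of classes pulled back from
manifolds of dimension less than $2n$, and it is again zero.
\end{proof}

\begin{thebibliography}{IMW}
\small

\bibitem[AB]{AB} B. Anchouche, I. Biswas, {\em Einstein--Hermitian
connections on polystable principal bundles over a compact K\"ahler
manifold}, Amer. J. Math. 123 (2001).

\bibitem[Ar]{Ar} M. Artin, {\em Algebraic approximation of structures over
complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Bea]{Bea} A. Beauville, {\em Vari\'et\'es k\"ahleriennes dont la
premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[BS]{BS} T. Beckmann, J. Song, {\em Second Chern class and Fujiki
constants of hyperk\"ahler manifolds}, arXiv:2201.07767.

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, {\em Fedosov quantization in
positive characteristic}, J. Amer. Math. Soc. 21 (2008).

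\bibitem[BZ]{BZ} F. Bogomolov, Yu. Zarhin, {\em Ordinary reduction of K3
surfaces}, Cent. Eur. J. Math. 7 (2009).

\bibitem[DP]{DP} C. De Concini, C. Procesi, {\em Quantum groups}, in Lecture
Notes in Math. 1565, Springer, 1993.

\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture},
arXiv:2610.12277.

\bibitem[Fa]{Fa} G. Faltings, {\em $p$-adic Hodge theory}, J. Amer. Math.
Soc. 1 (1988).

\bibitem[FWZ]{FWZ} J. Fu, S. Wang, Z. Zheng, {\em The second Betti number of
hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, {\em Deformation theory, generic
vanishing theorems, and some conjectures of Enriques, Catanese and
Beauville}, Invent. Math. 90 (1987).

\bibitem[Gu]{Gu} D. Guan, {\em On the Betti numbers of irreducible compact
hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. 8 (2001).

\bibitem[Ha]{Ha} C. Hacon, {\em A derived category approach to generic
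vanishing}, J. Reine Angew. Math. 575 (2004).

\bibitem[HS]{HS} N. Hitchin, J. Sawon, {\em Curvature and characteristic
numbers of hyper-K\"ahler manifolds}, Duke Math. J. 106 (2001).

\bibitem[Hu]{Hu} D. Huybrechts, {\em Compact hyperk\"ahler manifolds: basic
results}, Invent. Math. 135 (1999).

\bibitem[IMW]{IMW} S. Iyengar, L. Ma, M. Walker, {\em Lim Ulrich sequences
and Boij--S\"oderberg cones of sheaves on projective varieties}, Forum Math.
Sigma 11 (2023).

\bibitem[Ji]{Ji} C. Jiang, {\em Positivity of Riemann--Roch polynomials and
Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. 32 (2023).

\bibitem[KM]{KM} N. Katz, W. Messing, {\em Some consequences of the Riemann
hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ko]{Ko} M. Kontsevich, {\em Holonomic $D$-modules and positive
characteristic}, Japan. J. Math. 4 (2009).

\bibitem[Ma]{Ma} D. Matsushita, {\em On deformations of Lagrangian
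fibrations}, in K3 surfaces and their moduli, Progr. Math. 315, 2016.

\bibitem[OSV]{OSV} G. Oberdieck, J. Song, C. Voisin, {\em Hilbert schemes of
K3 surfaces, generalized Kummer, and cobordism classes of hyper-K\"ahler
manifolds}, Pure Appl. Math. Q. 18 (2022).

\bibitem[O'G]{OG} K. O'Grady, {\em Modular sheaves on hyperk\"ahler
varieties}, arXiv:1912.02659.

\bibitem[Og]{Og} A. Ogus, {\em Hodge cycles and crystalline cohomology}, in
Lecture Notes in Math. 900, Springer, 1982.

\bibitem[OA]{OA} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture},
preprint, 2026, github.com/openai/math.

\bibitem[RS]{RS} A. Ramanathan, S. Subramanian, {\em Einstein--Hermitian
connections on principal bundles and stability}, J. Reine Angew. Math. 390
(1988).

\bibitem[Sa]{Sa} J. Sawon, {\em Topological bounds on hyperk\"ahler
manifolds}, arXiv:2112.11617.

\bibitem[V1]{V-Hilb} M. Verbitsky, {\em Trianalytic subvarieties of the
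Hilbert scheme of points on a K3 surface}, alg-geom/9705004.

\bibitem[V2]{V-bun} M. Verbitsky, {\em Hyperholomorphic bundles over a
hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996).

\bibitem[V3]{V-des} M. Verbitsky, {\em Hypercomplex varieties}, Comm. Anal.
Geom. 7 (1999).

\bibitem[V4]{V-van} M. Verbitsky, {\em Quaternionic Dolbeault complex and
vanishing theorems on hyperk\"ahler manifolds}, Compos. Math. 143 (2007).

\end{thebibliography}

\end{document}
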